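# Nilpotent fundamental groups of algebraic varieties: a sharp vanishing theorem, and projective surfaces of class three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sharpen Rogov's vanishing theorem for the cohomology of nilpotent quotients of fundamental groups of normal varieties. Our bound is optimal, is uniform along the lower central series, and holds with arbitrary coefficients. We also construct smooth projective surfaces whose fundamental groups are torsion-free nilpotent of class 3 and of class 4. This disproves Campana's two-step conjecture in its original projective and compact Kähler form.

## 1. Introduction

Varieties are complex and irreducible. For a normal variety $X$, let $G_s$ be the largest torsion-free nilpotent quotient of $\pi_1(X)$ of class at most $s$. Its rational Maltsev Lie algebra $\mathfrak g_s$ carries the Morgan–Hain mixed Hodge structure, which is graded-polarizable and has negative weights. For a $G_s$-module $M$, consider the natural map
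$$\alpha^k_M\colon H^k(G_s,M)\to H^k(X,M).$$

### Previous results

Rogov [R1] proved that $\alpha^k_{\mathbb Z}=0$ for $k>\dim F^{-1}\mathfrak g_s$. (He writes $F^1$ for this step of the Hodge filtration.) He also proved that if $G_s$ has class at least 3, then $\alpha_{\mathbb Z}^k$ vanishes in some degree where its source is nonzero. This gives the aspherical case of the following conjecture.

> **Conjecture** (Campana [C] for projective and compact Kähler manifolds; asked in [AC] for normal quasi-projective varieties). If $\pi_1(X)$ is virtually nilpotent, then it is virtually nilpotent of class at most 2.

Projective examples of class 2 come from [SV], [C] and [CT]. For special varieties, see the positive results in [CDHP] and [JL]. Polevoy and Rogov [PR] recently disproved the quasi-projective version with an affine surface of virtual class 3. They also report quasi-projective examples of higher class found by Shimoji, and they record the compact case as open.

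Amram, Teicher and Vishne [ATV] found a projective surface whose fundamental group is nilpotent of class 3. That statement alone does not decide the conjecture, because in the presence of torsion the class can drop in a subgroup of finite index. We do not analyse their example here.

### New results

Put $2g=\dim \operatorname{Gr}^W_{-1}\mathfrak g_s$. Let $t$ be the dimension of the space of rational classes of type $(-1,-1)$ in $\operatorname{Gr}^W_{-2}\mathfrak g_s$. In §2 we define a canonical morphism $f\colon X\to P$, where $P$ is a principal $(\mathbb C^*)^t$-bundle over a $g$-dimensional abelian variety $A$. Let $d$ and $a$ be the dimensions of the images of $X$ in $P$ and in $A$, and put
$$\nu=a+d.$$
These data are the same for all $s\ge2$.

**Theorem A.** *Let $X$ be a normal variety.*

1. *The classifying map $X\to K(G_s,1)$ factors up to homotopy through a CW complex of dimension at most $\nu$. Hence $\alpha^k_M=0$ for all $k>\nu$ and all $M$.*
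2. *We have $\nu\le 2g+t\le\min(\dim F^{-1}\mathfrak g_s,\operatorname{rk}G_2)$. If $\nu=2g+t$, then $G_s\cong\pi_1(P)$. In particular, if $G_s$ has class at least 3, then $\nu<\dim F^{-1}\mathfrak g_s$ and $\alpha_M^k=0$ for all $k\ge \operatorname{rk}G_2$.*
3. *The bound is attained: $\alpha^\nu_{\mathbb Z}\neq0$ whenever $X$ is projective, and also when $s\ge 2$ and $X$ is a principal algebraic torus bundle over an abelian variety.*

**Corollary.** *A nilpotent group is the fundamental group of an aspherical normal variety if and only if it is the fundamental group of a principal algebraic torus bundle over an abelian variety.*

Compare [S] for smooth varieties. Our second theorem settles the compact case of the conjecture.

**Theorem B.** *There are smooth projective surfaces whose fundamental groups are torsion-free nilpotent of class exactly 3, and of class exactly 4.*

Finite-index subgroups of these groups have the same class, so the conjecture is false for projective manifolds. We do not know whether class 5 or more occurs for projective manifolds.

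The construction starts from the join used for the class 2 examples of [SV], [C] and [CT]. We fibre it over an abelian surface and take the Galois closure of a compact multisection. Liedtke [L] related Galois closures to central extensions and suggested using them to produce nilpotent groups of large class. Trace relations on Galois closures are used in [BPS]. In our setting the fundamental group of the base acts nontrivially on the central extension, and this action raises the class.

## 2. Proof of Theorem A

Write $\mathfrak g=\mathfrak g_s$, and let $\mathcal G$ be the corresponding complex unipotent group. We use the following properties of the higher Albanese map
$$\Phi\colon X\to \operatorname{Alb}^s=G_s\backslash\mathcal G/F^0\mathcal G$$
(see [HZ, §5] and [R1, §2]).

* The target is a $K(G_s,1)$, and $\Phi$ is a holomorphic classifying map.
* The map is horizontal: its local lifts $\gamma$ to $\mathcal G$ satisfy $\gamma^{-1}d\gamma\in F^{-1}\mathfrak g\otimes\Omega^1$.
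* The map is admissible. Let $U\subset X$ be a smooth quasi-projective dense open set, and $\overline U$ a normal crossing compactification. In a small boundary chart, $\Phi$ lifts to
$$\exp\Big(\sum_j\frac{\log z_j}{2\pi i}N_j\Big)\Psi(z).\tag{1}$$
Here $\Psi$ is a holomorphic map from the whole polydisc to $\mathcal G$, and the $N_j\in W_{-2}\mathfrak g$ are the rational, commuting logarithms of the local monodromies.

**The bundle $P$.** The polarizable Hodge structure $\operatorname{Gr}^W_{-2}\mathfrak g$ is the direct sum of $\mathbb Q(1)^t$ and a unique complementary Hodge structure. Let $\mathfrak k\subset W_{-2}\mathfrak g$ be the preimage of that complement. It is an ideal, because $[\mathfrak g,\mathfrak k]\subset W_{-3}\subset\mathfrak k$.

Let $P$ and $A$ be the analogous double quotients for $\mathfrak h=\mathfrak g/\mathfrak k$ and for $\mathfrak g/W_{-2}$. Then $A$ is an abelian variety, and $P\to A$ is a principal $(\mathbb C^*)^t$-bundle, which is algebraic by GAGA. Let $f\colon X\to P$ be induced by $\Phi$. Similar bundles appear in [R2] and [JL].

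Let $n_j\in\mathbb Z^t$ be the image of $N_j$ in $\mathfrak h$. By (1), locally $f=\prod z_j^{n_j}\cdot f_0$, where $f_0$ is a holomorphic map from the polydisc to $P$. So $f$ is rational as well as holomorphic, and hence it is a morphism.

**Extension to a proper map.** We claim that $n_j=0$ implies $N_j=0$. Taking residues in the horizontality condition gives $\operatorname{Ad}(\Psi(0))^{-1}N_j\in F^{-1}\mathfrak g$. The adjoint action is trivial on $\operatorname{Gr}^W\mathfrak g$. So if $N_j\ne0$, its leading term in $\operatorname{Gr}^W\mathfrak g$ is rational, has weight at most $-2$, and lies in $F^{-1}\cap\overline{F^{-1}}$. It therefore has type $(-1,-1)$, and $n_j\neq0$.

Choose $\overline U$ so that $f$ extends to a morphism to the $(\mathbb P^1)^t$-bundle compactifying $P$. Let $U'$ be the preimage of $P$. Every boundary component meeting $U'$ has $n_j=0$, and hence $N_j=0$. By (1), $\Phi$ extends to $U'$. Let $U'\to Y\to P$ be the Stein factorization of the proper map $U'\to P$.

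**Descent to $Y$.** Let $Z$ be a resolution of a component of a fibre of $U'\to Y$. We show by induction on $w\ge2$ that $\Phi|_Z$ is constant modulo $W_{-w}$. This is clear for $w=2$.

Suppose it holds for $w$, and put $V=\operatorname{Gr}^W_{-w}\mathfrak g$. Modulo $W_{-w-1}$, we obtain a horizontal holomorphic map $Z\to V_{\mathbb Z}\backslash V_{\mathbb C}/F^0V$. The induced map $V_{\mathbb C}^*\to H^1(Z,\mathbb C)$ is real. It sends $F^1V^*$ into $H^{1,0}(Z)$, and it kills $F^2V^*$ by horizontality.

It therefore kills the types $(p,q)$ with $p\ge2$ or $q\ge2$. The only possible remaining type is $(1,1)$, which maps into $H^{1,0}\cap H^{0,1}=0$. So the map from $Z$ lifts to the vector space $V_{\mathbb C}/F^0V$ and is constant. This completes the induction.

Thus $\Phi$ descends to a continuous map $Y\to\operatorname{Alb}^s$. Since $X$ is normal and $Y\to P$ is finite, the map $U\to Y$ extends to $X$. By density, $\Phi$ factors through $Y$.

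**Proof of (1).** The variety $Y$ has dimension $d$ and is affine over an $a$-dimensional closed subvariety of $A$. So there is an affine morphism $Y\to\mathbb P^a$.

Following Jouanolou, let $J$ be the affine variety of pairs consisting of a point of $\mathbb P^a$ and a hyperplane not containing it. It is a $\mathbb C^a$-bundle over $\mathbb P^a$. Hence $Y\times_{\mathbb P^a}J$ is affine of dimension $\nu$ and is homotopy equivalent to $Y$. A Stein space of dimension $\nu$ has the homotopy type of a CW complex of dimension at most $\nu$ [H]. This proves (1).

**Proof of (2).** We have $a\le g$ and $d\le g+t$. The quotient $\mathfrak h$ has dimension $2g+t$, has class at most 2, and satisfies $F^{-1}\mathfrak h=\mathfrak h_{\mathbb C}$. This gives the inequalities.

Suppose $\nu=2g+t$. Then $Y\to P$ is finite and surjective. As $P$ is smooth, $H^2(P,\mathbb Q)\to H^2(Y,\mathbb Q)$ is injective. This map factors through $H^2(\operatorname{Alb}^s,\mathbb Q)$. By Nomizu's identification of nilmanifold cohomology with Lie algebra cohomology, $H^2(\mathfrak h)\to H^2(\mathfrak g)$ is injective.

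The abelianization of $\mathfrak g$ is a quotient of $H_1(U,\mathbb Q)$, so it has only the types $(-1,0)$, $(0,-1)$ and $(-1,-1)$. Thus $\mathfrak k\subset[\mathfrak g,\mathfrak g]$, and $H^1(\mathfrak h)=H^1(\mathfrak g)$. The exact sequence
$$H^1(\mathfrak h)\to H^1(\mathfrak g)\to(\mathfrak k/[\mathfrak g,\mathfrak k])^*\to H^2(\mathfrak h)\to H^2(\mathfrak g)$$
gives $\mathfrak k=[\mathfrak g,\mathfrak k]$. By nilpotency $\mathfrak k=0$, so $G_s=\pi_1(P)$.

**Proof of (3) and of the Corollary.** If $X$ is projective, then $f(X)$ is finite over $A$, so $\nu=2a$. The $a$-th power of an ample class on $A$ has nonzero pullback to $X$. Hence $\alpha^\nu_{\mathbb Z}\ne0$.

Now let $X$ be aspherical with nilpotent fundamental group of rank $r$ and class at most $s$. The group is torsion-free, so it equals $G_s$, and $\alpha^r_{\mathbb Z}\neq0$. Hence $r\le\nu\le2g+t\le r$. This gives $\nu=r$ and $\pi_1(X)=\pi_1(P)$. Finally, principal torus bundles over abelian varieties are aspherical, with fundamental group of class at most 2. ∎

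## 3. Families with small boundary

The rest of the paper proves Theorem B, with notation independent of §2. We use three standard facts about a smooth connected variety $V$.

* **(T1)** If $V'\subset V$ is a dense Zariski open set, then $\pi_1(V')\to\pi_1(V)$ is onto. Its kernel is normally generated by meridians of the divisorial components of $V\setminus V'$.
* **(T2)** [GM, Part II, §§1.1, 5.1]. Let $V\to\mathbb P^l$ be quasi-finite, and let $V'$ be the preimage of a general linear subspace of codimension $r$. Then $\pi_i(V')\to\pi_i(V)$ is bijective for $i<\dim V-r$ and onto for $i=\dim V-r$.
* **(T3)** [N, Lemma 1.5]. Let $V\to T$ be a morphism to a smooth variety, with connected general fibre $F$. Suppose that, outside a subset of codimension at least 2 in $T$, every fibre contains a point where the morphism is smooth. Then $\pi_1(F)\to\pi_1(V)\to\pi_1(T)\to1$ is exact.

Fix an abelian surface $A\subset\mathbb P^l$. Put $M=\mathcal O_A(1)$ and $\Lambda=\pi_1(A)$. Let $\theta=c_1(M)$, viewed as an alternating form on $\Lambda$.

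The total space of $M^{\oplus r}$ is the complement of the vertex $\mathbb P^{r-1}$ in the cone over $A$ in $\mathbb P^{l+r}$. The vertex has codimension 3 in this cone.

**Definition.** Let $N$ be a free abelian group of finite rank with a $\Lambda$-action. A *good family of type $N$* is a smooth surjective morphism $q\colon Q\to A$, with connected fibres of dimension $n\ge2$, such that:

* $Q$ is open in a projective variety $\overline Q$, and $\partial=\overline Q\setminus Q$ has codimension at least 3;
* $\pi_1(Q)=N\rtimes\Lambda$ over $\Lambda$, and the two projections induce an isomorphism $\pi_1(Q\times_AQ)\cong N^2\rtimes\Lambda$.

### The family $Q_3$

The join of two copies of $A$ in $\mathbb P^{2l+1}$ has dimension 5. Removing the two copies of $A$ leaves the $\mathbb C^*$-bundle of $M\boxtimes M^{-1}$ over $A\times A$. Let $Q_3$ be its pullback under the isogeny $(x,u)\mapsto(u+x,u-x)$, and map $Q_3$ to $A$ by $x$. The normalization of the join in the function field of $Q_3$ is a projective compactification with boundary of dimension 2.

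The map $Q_3\to A$ is a topological fibre bundle. The Chern class of $Q_3\to A\times A$ vanishes on both factors, and its value on $((\lambda,0),(0,v))$ is $2\theta(\lambda,v)$. Hence $Q_3\to A$ has a continuous section and is good of type
$$N_3=\Lambda\oplus\mathbb Z\epsilon,\qquad \lambda\cdot v=v+2\theta(\lambda,v)\epsilon,\qquad\lambda\cdot\epsilon=\epsilon,\tag{2}$$
for a suitable generator $\epsilon$ of $\pi_1(\mathbb C^*)$.

### Universal equations

Let $Q$ be any good family, and embed $\overline Q$ in a projective space. Let $j\colon Q\to\overline Q$ be the inclusion. Let $\mathcal F\subset j_*q^*M^{-1}$ consist of the local sections whose product with every $\sigma\in H^0(A,M)$ lies in the ideal sheaf $\mathcal I_\partial$.

This sheaf is quasi-coherent and embeds in $\mathcal I_\partial$, so it is coherent. On $Q$ it equals $q^*M^{-1}$. Choose $k>5$ such that $\mathcal F(k-5)$ is globally generated, and put $R=H^0(\overline Q,\mathcal F(k))$. Then:

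* **(R1)** For $\varphi\in R$ and $\sigma\in H^0(A,M)$, the product $\sigma\varphi$ is a section of $\mathcal O_{\overline Q}(k)$ vanishing on $\partial$.
* **(R2)** For distinct $y_i\in Q$ and $\sum a_i\le6$, the jet map $R\to\bigoplus_i\mathcal O_{Q,y_i}/\mathfrak m_{y_i}^{a_i}$, defined using local trivializations, is onto.

For (R2), multiply a section of $\mathcal F(k-5)$ that is nonzero at all the $y_i$ by quintic forms.

Since $\dim\partial\le n-1$, we can choose $F_1,\dots,F_n\in H^0(\overline Q,\mathcal O(k))$ with no common zero on $\partial$. Let $B$ be the total space of $(M\otimes R)^{\oplus n}$ over $A$. For $b=(x,c_1,\dots,c_n)\in B$, each $c_i$ defines a section of $\mathcal O(k)$ on the fibre $Q_x$. Put
$$I=\{(b,y): y\in Q_x,\ (F_i+c_i)(y)=0\text{ for }1\le i\le n\}.$$
By (R2), $I\to Q$ is a bundle of affine spaces. Thus $I$ is smooth and connected, and $\dim I=\dim B$.

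**Lemma 1.** *The map $I\to B$ is proper. Let $B^f$ be the open set over which it is finite, and let $I^f$ be its preimage. For every $x\in A$, the complement of $B^f_x$ in $B_x$ has codimension at least 3, and the complement of $I^f_x$ in $I_x$ has codimension at least 2.*

*Proof.* Fix a nonzero $\sigma\in H^0(A,M)$. By (R1), the closed subset of $\overline Q\times R^n$ defined by the equations $F_i+\sigma\varphi_i=0$ lies in $Q\times R^n$. It is proper over $R^n$, hence over $A\times R^n$. Over $\{\sigma\ne0\}\subset A$, this map is $I\to B$. This proves properness.

By (R2), the set of $(b,y_1,y_2,y_3)$ with $b\in B_x$ and distinct $y_i\in I_b$ has dimension $\dim B_x$. So the locus in $B_x$ where $\dim I_b=\delta\ge1$ has codimension at least $3\delta$. Its preimage in $I_x$ has codimension at least $2\delta$. ∎

### The family $Q_4$

Apply this construction to $Q_3$, and put $Q_4=I^f\times_AI^f$.

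**Lemma 2.** *The family $Q_4\to A$ is good of type $N_4=N_3\oplus N_3$.*

*Proof.* It is smooth with connected fibres. For $i=1,2$, the $i$-th fibre power of $Q_4$ is open in a bundle of affine spaces over the $2i$-th fibre power of $Q_3$. By Lemma 1, its complement has codimension at least 2. So (T1) gives the required fundamental groups.

The variety $Q_4$ is finite and surjective over $B^f\times_AB^f$. The latter is open in a projective cone over $A$, with complement of codimension at least 3. The normalization of that cone in the function field of $Q_4$ is the required compactification. ∎

## 4. The universal Galois closure

Let $Q$ be good of type $N$, and form $I\to B$ for this $Q$. The map $I^f\to B^f$ is finite and flat. Let $m$ be its degree.

Write $b=(b',c)$, where $b'=(x,c_1,\dots,c_{n-1})$ and $c=c_n\in V:=M_x\otimes R$. The first $n-1$ equations define a subscheme $C=C_{b'}\subset Q_x$. Call a point of $C$ *regular* if these equations have independent differentials on $Q_x$ there. The fibre $I_b$ is the zero scheme $D_c$ of $F_n+c$ on $C$. By (R2) and Bertini's theorem, for general $b'$ the scheme $C$ is a connected curve all of whose points are regular.

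Let $B^\circ\subset B^f$ be the open set where $I_b$ has at least $m-2$ distinct points, all regular on $C$. It contains the open set $B^{\rm et}$ over which $I\to B$ is étale. Define
$$W=\{(b,y_1,\dots,y_m): b\in B^\circ,\ y_1+\dots+y_m=I_b\text{ as cycles}\}.$$
This is finite over $B^\circ$ and carries an action of $S_m$. The maps $y_i\colon W\to Q$ induce a homomorphism
$$\Pi:=\pi_1(W)\to N^m\rtimes\Lambda,$$
where base points are joined by paths in a fibre of $q$. Let $Z$ be its kernel. Put $\Pi_1=\ker(\Pi\to\Lambda)$ and $H=\Pi_1/Z\subset N^m$.

**Proposition 3.** *The variety $W$ is smooth and connected, and $\Pi\to\Lambda$ is onto. Moreover,*
$$H_{\mathbb Q}=\{(v_i)\in N_{\mathbb Q}^m:\textstyle\sum v_i=0\},$$
*and $Z$ is finitely generated abelian of rank at most $\dim\bigwedge^2N_{\mathbb Q}$.*

*Proof.*

**Step 1: local structure.** Let $b\in B^\circ$. Near a point of multiplicity $a\ge2$ in $I_b$, choose a relative coordinate on the curves $C_{b'}$. Replace the last equation by its Weierstrass polynomial of degree $a$. The multiplicities of the multiple points sum to at most 4. So by (R2), the non-leading coefficients of all these polynomials have independent differentials on $B$.

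Thus $W\to B^\circ$ is locally a product of quotient maps $\mathbb C^a\to\mathbb C^a/S_a$ and an identity map. In particular, $W$ is smooth. The fixed locus $W^\tau=\{y_1=y_2\}$ of $\tau=(12)$ is a smooth hypersurface.

The set $\Delta=B\setminus B^{\rm et}$ is irreducible. Indeed, it is the image of the locus in $I$ where the $n\times n$ Jacobian along $Q_x$ is singular. That locus is irreducible by (R2) and the irreducibility of the determinant.

**Step 2: monodromy.** Suppose $C$ has only finitely many non-regular points. Let $\xi$ be an effective divisor of degree at most 6 supported at regular points. By (R2),
$$V_\xi=\{c\in V:D_c\supset\xi\}$$
is an affine subspace of codimension $\deg\xi$. A dimension count gives:

$(*)$ If $\deg\xi\le4$ and $c\in V_\xi$ is general, then $D_c-\xi$ consists of distinct regular points outside $\xi$.

Indeed, a further double point imposes two conditions and moves in one dimension. A further zero at a prescribed point imposes one condition.

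Now take $b'$ general, and let $\xi=0$ or $\xi=y_1+y_2$ with $y_1\ne y_2$. The monodromy of the points of $D_c-\xi$ over $V_\xi$ is doubly transitive. This is because the choices of $c$ with two distinct further points form a bundle of affine spaces over an open subset of $C^2$. The monodromy also contains a transposition, by $(*)$ and (R2) applied to $\xi+2y$. So it is the full symmetric group. Taking $\xi=0$ shows that $W$ is connected.

**Step 3: an exact sequence.** Let
$$T=\{(b',y_1,y_2):y_1,y_2\in C_{b'},\ y_1\ne y_2\}.$$
This is a bundle of affine spaces over the complement of the diagonal in $Q\times_AQ$. Since $n\ge2$, we have $\pi_1(T)=\pi_1(Q\times_AQ)$. By Step 2, the general fibre $W_t$ of $W\setminus W^\tau\to T$ is connected.

We check the remaining hypothesis of (T3). The $(n-1)\times n$ matrices of non-maximal rank have codimension 2. So by (R2), the locus in $T$ where $y_1$ or $y_2$ is non-regular has codimension 2.

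Requiring a third point $y\in Q_x$ to be a non-regular point of $C$ imposes $n+1$ conditions, while $y$ moves in dimension $n$. Such pairs $(t,y)$ therefore form a set of dimension at most $\dim T-1$. Hence the locus where $C$ has infinitely many non-regular points has codimension at least 2 in $T$.

For any other $t$, statement $(*)$ gives a point of the fibre lying over $B^{\rm et}$. There $W$ is étale over the bundle of affine spaces $\{(t,c):c\in V_{y_1+y_2}\}$, so it is smooth over $T$.

By (T3) and (T1), the map $\Pi\to\pi_1(Q\times_AQ)$ is onto, and its kernel $K$ is the image of $\pi_1(W_t)$. In particular, $\Pi\to\Lambda$ and the first projection $H\to N$ are onto. Also $Z\subset K$.

**Step 4: for some $w\in W^\tau$, the group $K$ lies in the image of $\pi_1(W^\tau,w)$.** We let $y_1$ and $y_2$ collide. Since $W_t$ is not compact, we must control its behaviour at infinity.

Fix a general $b'$, and let $\overline C$ be the smooth completion of $C$. The points of $\overline C\setminus C$ map to $\partial$. By (R1), all elements of $V$ vanish at these points, and so do $F_1,\dots,F_{n-1}$. Hence $F_n$ does not vanish there.

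Consider tuples $p=(y_1,y_2,c,c')$, where $c\in V_{y_1+y_2}$ and $c'\in V$ vanishes on the divisor $y_1+y_2$. They form a bundle of affine spaces over all of $C\times C$. A general tuple $p_0=(y,y,c,c')$ over the diagonal has the following properties.

* (a) The line $c+\mathbb Cc'$ lies in $B^\circ$.
* (b) The section $c'$ vanishes to order exactly 2 at $y$. Its other zeros on $C$ are simple and are not zeros of $F_n+c$.
* (c) At each point of $\overline C\setminus C$, the section $c'$ has the smallest vanishing order attained by an element of $V$.

To see (a), note that an element of $V_{2y}$ outside $B^\circ$ has a zero scheme containing one of
$$4y,\qquad 3y+2y',\qquad 2y+3y',\qquad 2y+2y'+2y''.$$
By (R2), these elements form a set of codimension at least 2 in $V_{2y}$, which a general line avoids. Property (b) follows from the dimension count used for $(*)$.

For (c), the elements with non-minimal order at a given boundary point form a hyperplane in $V$. This hyperplane can contain the subspace of elements vanishing on $2y$ for at most one $y$, because any two such subspaces span $V$ by (R2).

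For $p$ near $p_0$, put $\psi_p=-(F_n+c)/c'$ and cancel the common divisor $y_1+y_2$. This gives a holomorphic family of maps $\psi_p\colon\overline C\to\mathbb P^1$, with
$$D_{c+\zeta c'}=y_1+y_2+\psi_p^*(\zeta)\qquad(\zeta\in\mathbb C).$$
By (b) and (c), the poles of $\psi_p$ have constant multiplicities and stay away from $y_1,y_2$. Near each pole, $\psi_p=z^{-e}$ in a coordinate $z$ depending holomorphically on $p$. Outside these neighbourhoods, $\psi_p$ is uniformly bounded.

So there is an $r_0$ such that, for all $p$ near $p_0$ and all $|\zeta|\ge r_0$, the divisor $\psi_p^*(\zeta)$ is reduced and avoids $y_1,y_2$. Together with (a) and compactness of the disc $|\zeta|\le r_0$, this shows that the whole line $c+\mathbb Cc'$ lies in $B^\circ$ for $p$ near $p_0$.

Let $L_p\subset W$ consist of the points over this line whose first two entries are $y_1,y_2$. The map $L_p\to\mathbb C$ is finite and is an unramified covering over $|\zeta|\ge r_0$. Thus $L_p$ deformation retracts onto its compact part $L'_p$ over $|\zeta|\le r_0$.

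We have $L'_{p_0}\subset W^\tau$, and $W\to B^\circ$ is proper. So for $p$ close to $p_0$, the set $L'_p$ lies in a fixed tubular neighbourhood of $W^\tau$.

Choose such a $p$ with $t=(b',y_1,y_2)$ general and with the line general in $V_{y_1+y_2}$. Apply (T2) to the quasi-finite map $W_t\to V_{y_1+y_2}$. It shows that $L_p$ is connected and that $\pi_1(L_p)\to\pi_1(W_t)$ is onto. Hence $K$ is the image of $\pi_1(L'_p)$. Retracting the tubular neighbourhood proves the claim. The change of base point is harmless because $K$ is normal.

**Step 5: centrality.** Let $\Gamma$ be the group of all lifts of elements of $S_m$ to the universal cover $\widetilde W$. It is an extension of $S_m$ by $\Pi$. It is also a quotient of $\pi_1(B^{\rm et})$, and the map $\pi_1(B^{\rm et})\to\pi_1(B)=\Lambda$ factors through it. Put $\Gamma_1=\ker(\Gamma\to\Lambda)$.

Let $\tilde\tau\in\Gamma$ be the lift of $\tau$ that fixes a chosen point over $w$. It is an involution fixing a hypersurface of $\widetilde W$. By the local model of Step 1, it is the image of a meridian of $\Delta$. Since $\Delta$ is irreducible, (T1) shows that $\Gamma_1$ is generated by the $\Gamma$-conjugates of $\tilde\tau$.

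Conjugation by $\tilde\tau$ acts on $\pi_1(W,w)$ as $\tau_*$. By Step 4, it fixes $K$ pointwise, and hence fixes $Z$ pointwise. The subgroup $Z$ is normal in $\Gamma$, because $S_m$ permutes the maps $y_i$. So every conjugate of $\tilde\tau$ centralizes $Z$. Therefore **$Z$ is central in $\Gamma_1$**.

**Step 6: ranks.** The morphism $B^{\rm et}\to A$ is smooth, with nonempty connected fibres. By (T3), $\Gamma_1$ is finitely generated. It is also generated by involutions, so $H_1(\Gamma_1,\mathbb Z)$ is finite.

The group $\Gamma_1/Z$ is an extension of $S_m$ by $H$, where $S_m$ acts on $H\subset N^m$ by permuting coordinates. To see this action, pull back the equivariant map $W\to Q\times_A\dots\times_AQ$ to the universal cover of $A$.

It follows that $(H_{\mathbb Q})_{S_m}=H_1(\Gamma_1/Z,\mathbb Q)=0$. Thus $H_{\mathbb Q}\subset N_{\mathbb Q}\otimes\mathrm{St}$, where $\mathrm{St}\subset\mathbb Q^m$ is the sum-zero representation. This representation is absolutely irreducible, so $H_{\mathbb Q}=N'\otimes\mathrm{St}$ for some subspace $N'$. Since $H\to N$ is onto, $N'=N_{\mathbb Q}$.

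Finally, the central extension gives an exact sequence
$$H_2(\Gamma_1/Z,\mathbb Z)\to Z\to H_1(\Gamma_1,\mathbb Z).$$
The group $\Gamma_1/Z$ is finitely generated and virtually abelian. Hence $Z$ is finitely generated, and
$$\operatorname{rk}Z\le\dim\big(\textstyle\bigwedge^2(N_{\mathbb Q}\otimes\mathrm{St})\big)_{S_m}=\dim\bigwedge^2N_{\mathbb Q}.$$
The last equality holds because $\mathrm{St}$ has a unique invariant bilinear form up to scale, and that form is symmetric. ∎

## 5. Proof of Theorem B

Let $s\in\{3,4\}$. Apply §4 to $Q=Q_s$ and $N=N_s$.

### The surface

The variety $B$ is the total space of $M^{\oplus r}$ for some $r$, so it is a cone minus its vertex. A general linear subspace of codimension $r$ meets the cone in the graph of a section $A\to B$. By Lemma 1, this graph lies in $B^f$.

Let $X^\circ\subset W$ be the preimage of the graph. By Bertini's theorem and (T2), it is a smooth connected surface with $\pi_1(X^\circ)=\Pi$.

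Let $X_0$ be the normalization of $A$ in the function field of $X^\circ$. It is a projective surface containing $X^\circ$ as an open set, and $X_0/S_m=A$. The restriction of $I$ to the graph is finite over $A$. So the maps $y_i$ extend to morphisms $y_i\colon X_0\to Q$ over $A$, which $S_m$ permutes.

Let $X\to X_0$ be a projective resolution that is an isomorphism over $X^\circ$. By (T1), we obtain
$$\Pi\twoheadrightarrow\pi_1(X)\to\pi_1(X_0)\to N^m\rtimes\Lambda.$$

### The trace relation

Put $U=N_{\mathbb Q}\otimes N_{\mathbb Q}$, with the diagonal $\Lambda$-action. The projection $N\rtimes\Lambda\to N$ is a crossed homomorphism, so it defines a class $e\in H^1(Q,N_{\mathbb Q})$ with local coefficients. The class
$$\sum_{i=1}^m y_i^*(e\cup e)\in H^2(X_0,U)$$
is $S_m$-invariant. Since $U$ is a rational local system pulled back from $A=X_0/S_m$, this class comes from $H^2(A,U)=H^2(\Lambda,U)$. Represent it there by a normalized cocycle $\kappa$.

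Let $E$ be the extension of $N_{\mathbb Q}^m\rtimes\Lambda$ by $U$ with multiplication
$$(u,v,\lambda)(u',v',\lambda')=\Big(u+\lambda u'+\sum_i v_i\otimes\lambda v_i'-\kappa(\lambda,\lambda'),\ v+\lambda v',\ \lambda+\lambda'\Big).$$
Its extension class pulls back to zero in $H^2(X_0,U)$. The map $H^2(\pi_1(X_0),U)\to H^2(X_0,U)$ is injective, so $\pi_1(X_0)\to N^m\rtimes\Lambda$ lifts to $E$. Let
$$\rho\colon\Pi\twoheadrightarrow\pi_1(X)\to E$$
be the resulting homomorphism, and put $G=\rho(\Pi)$. The group $E$ is torsion-free, so $G$ is too.

### The kernel is finite

Write $v\wedge v'=v\otimes v'-v'\otimes v$, so that $\bigwedge^2N_{\mathbb Q}\subset U$. In $E$, the commutator of two elements lying over $(v_i),(v'_i)\in N_{\mathbb Q}^m$ is $\sum_i v_i\wedge v_i'$.

By Proposition 3, $H$ contains a nonzero multiple of $(v,-v,0,\dots,0)$ for every $v\in N$. Therefore
$$\rho([\Pi_1,\Pi_1])\ \text{ spans }\ \textstyle\bigwedge^2N_{\mathbb Q}.\tag{3}$$

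Now $[\Pi_1,\Pi_1]\subset Z$, and $Z$ is finitely generated abelian of rank at most $\dim\bigwedge^2N_{\mathbb Q}$. By (3), the map $\rho|_Z$ has finite kernel, and
$$G\cap U=\rho(Z)\subset\textstyle\bigwedge^2N_{\mathbb Q}.\tag{4}$$
Since $\ker\rho\subset Z$, the surjection $\pi_1(X)\to G$ has finite kernel.

### The class is at most $s$

Write $\gamma_1E=E$ and $\gamma_{i+1}E=[E,\gamma_iE]$. Let $N_0\subset N_{\mathbb Q}$ be spanned by $\epsilon$ if $s=3$, and by the two copies $\epsilon,\epsilon'$ if $s=4$. By (2), $\Lambda$ acts trivially on $N_0$ and on $N_{\mathbb Q}/N_0$. Put
$$U'=N_0\otimes N_{\mathbb Q}+N_{\mathbb Q}\otimes N_0.$$

The multiplication formula shows that the preimage of $N_0^m$ in $E/U'$ is central, with abelian quotient. Hence
$$\gamma_3E\subset U',\qquad\gamma_4E\subset N_0\otimes N_0,\qquad\gamma_5E=1.$$
So $G$ has class at most 4. If $s=3$, then (4) gives $\gamma_4G\subset\bigwedge^2N_0=0$.

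### The class is at least $s$

The group $G$ maps onto $\Lambda$. The commutator of an element over $\lambda$ with $u\in U$ is $(\lambda-1)u$. By (3), $\gamma_2G$ contains a nonzero multiple of every element of $\bigwedge^2N_{\mathbb Q}$. Choose $\lambda,v\in\Lambda$ with $\mu=2\theta(\lambda,v)\ne0$.

If $s=3$, choose a nonzero $v'\in\Lambda\subset N_3$ with $\theta(\lambda,v')=0$. Then
$$(\lambda-1)(v\wedge v')=\mu\,\epsilon\wedge v'\neq0,$$
so $\gamma_3G\ne1$.

If $s=4$, place $v$ in the first summand of $N_4$, and let $v'$ be its copy in the second. Then
$$(\lambda-1)^2(v\wedge v')=2\mu^2\,\epsilon\wedge\epsilon'\ne0,$$
so $\gamma_4G\ne1$.

### Conclusion

The group $G$ is finitely generated, torsion-free and nilpotent of class exactly $s$. The group $\pi_1(X)$ maps onto $G$ with finite kernel. It is therefore virtually polycyclic, and hence residually finite.

Choose a finite-index subgroup of $\pi_1(X)$ meeting that kernel trivially. It is isomorphic to a finite-index subgroup of $G$, so it is torsion-free nilpotent of class $s$. The corresponding finite étale cover of $X$ is the required smooth projective surface. ∎
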